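\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\Orb}{\mathbb O}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\mathsf e}
\newcommand{\Gh}{\widehat G}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Par}{\mathrm{Par}}
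\newcommand{\Perv}{\mathrm{Perv}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pH}{{}^pH}
\newcommand{\pD}{{}^pD}

\title{On Hecke operators and irreducible perverse sheaves for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hecke operators of Fargues and Scholze on all irreducible perverse $\overline\Q_\ell$-sheaves on the stack of rank $n$ bundles on the Fargues--Fontaine curve. Such a sheaf is given by an $L$-parameter $\psi$ and an irreducible representation of its centralizer. We prove that the Hecke operators act by tensor product on this representation, in degrees prescribed by the $\SL_2$ of $\psi$, up to sheaves whose $\SL_2$ is strictly larger. The error terms vanish if and only if $\psi$ is generic. This extends a theorem of Nguyen to every parameter, and produces semisimple perverse Hecke eigensheaves with non-trivial Arthur $\SL_2$.
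\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix two distinct primes $p$ and $\ell$ and a finite extension $E$ of $\Q_p$ with Weil group $W$, and put $k=\overline\Q_\ell$. In the program of Fargues and Scholze \cite{FS}, the smooth representations of $\GL_n(E)$ and of the inner forms of its Levi subgroups become sheaves on the strata of the stack $\Bun_n$. Each algebraic representation $V$ of $\Gh=\GL_n$ gives a Hecke operator $T_V$ with an action of $W$. These operators extend to the spectral action $\star$ of perfect complexes on the stack of $L$-parameters.

Nguyen \cite[Theorem 1.2]{Ngu} computed this action at a parameter $\phi=\phi_1\oplus\dots\oplus\phi_r$ whose irreducible summands are pairwise distinct up to unramified twist. He attaches to each character $\chi$ of the centralizer $S_\phi=\mathbb G_m^r$ a line bundle $C_\chi$ and a sheaf $\F_\chi$ on one stratum, and proves that
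\begin{equation}\label{eq:nguyen}
C_\chi\star\F_1\simeq\F_\chi .
\end{equation}
Zou \cite{Zou} only needs $\phi_i\not\simeq\phi_j$ and $\phi_i\not\simeq\phi_j(1)$ for $i\neq j$, and allows integral coefficients.

Our goal is to remove the hypothesis on the parameter. Two changes are necessary. Extension by zero has to be replaced by intermediate extension, and the $\SL_2$ of a parameter has to be read as an Arthur $\SL_2$.

\subsection{Hecke operators on irreducible perverse sheaves}\label{ss:main}

Let $\psi:W\times\SL_2\to\GL_n(k)$ be any $L$-parameter, semisimple on $W$. Write $\psi=\bigoplus_a\Delta_a^{m_a}$ with distinct irreducible $\Delta_a$, so that the centralizer is $S_\psi=\prod_a\GL_{m_a}$. Let $\chi\in\Irr(S_\psi)$ have highest weight $(d_{a,1}\geq\dots\geq d_{a,m_a})_a$. We attach three objects to it.
\begin{itemize}
\item The element $b_\chi\in B(\GL_n)$ corresponds to the direct sum, over all $(a,i)$, of the semistable bundles of rank $\dim\Delta_a$ and degree $d_{a,i}$.
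\item Grouping the summands of $\psi$ by slope gives an $L$-parameter of $G_{b_\chi}$. Let $\pi_{\psi,\chi}$ be the Aubert--Zelevinsky dual of the corresponding irreducible representation of $G_{b_\chi}(E)$.
\item The perverse sheaf $\F_{\psi,\chi}$ is the intermediate extension of $\pi_{\psi,\chi}$ to $\Bun_n$.
\end{itemize}
Every intermediate extension of an irreducible representation arises in this way exactly once. Apart from the duality, this is the parametrization of \cite{BMO}.

Let $h_\psi$ be the image of $\mathrm{diag}(1,-1)\in\mathfrak{sl}_2$. Its $j$-eigenspace $V_j\subset V$ is a representation of $S_\psi\times W$. We compare the elements $h_\psi$ by the dominance order. Let $\Perv_{>\psi}$ be the category of perverse sheaves all of whose constituents $\F_{\psi',\chi'}$ satisfy $h_{\psi'}>h_\psi$. Recall that $\psi$ is \emph{generic} if $L(s,\mathrm{Ad}\circ\psi)$ is regular at $s=1$, that is, if no two of its Zelevinsky segments are linked.

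\begin{theorem}\label{thm:main}
Let $\psi$ be an arbitrary $L$-parameter of $\GL_n$.
\begin{enumerate}
\item For all $\chi$, $V$ and $j$, there is a $W$-equivariant isomorphism
\[
\pH^j(T_V\F_{\psi,\chi})\simeq\bigoplus_{\chi'\in\Irr(S_\psi)}\F_{\psi,\chi'}\boxtimes\Hom_{S_\psi}(\chi',V_j\otimes\chi)(-\tfrac j2)
\]
in the Serre quotient by $\Perv_{>\psi}$.
\item If $\psi$ is generic, then for all $\chi$ and $V$ there is a $W$-equivariant isomorphism of complexes on $\Bun_n$
\[
T_V\F_{\psi,\chi}\simeq\bigoplus_{j\in\Z}\ \bigoplus_{\chi'\in\Irr(S_\psi)}\F_{\psi,\chi'}\boxtimes\Hom_{S_\psi}(\chi',V_j\otimes\chi)(-\tfrac j2)[-j].
\]
\item If $\psi$ is not generic, then the formula in (2) fails for $V=\std$ and some $\chi$.
\end{enumerate}
\end{theorem}

When $\psi=\phi$ is trivial on $\SL_2$, each $\chi$ defines a vector bundle $C_\chi$ near $\phi$ (see \S\ref{ss:spectral}). We obtain the exact range of validity of \eqref{eq:nguyen}.

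\begin{corollary}\label{cor:ss}
Let $\phi$ be any semisimple $L$-parameter. Then $C_\chi\star\F_{\phi,1}\simeq\F_{\phi,\chi}$ modulo complexes whose constituents have non-trivial $\SL_2$. The isomorphism holds on the nose for all $\chi$ if and only if $\Hom_W(\phi,\phi(1))=0$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item Under Nguyen's hypothesis, $\F_{\phi,\chi}$ is his sheaf $\F_\chi$, by Proposition \ref{prop:lines}. The condition of Corollary \ref{cor:ss} allows arbitrary multiplicities, and holds for instance for the trivial parameter. Hansen describes expectations for such parameters in \cite[\S2.3]{Han}.
\item If $\psi$ is the principal $\SL_2$, the $\F_{\psi,\chi}$ are the constant sheaves on the components of $\Bun_n$, and (2) for $V=\std$ is the cohomology of $\mathbb P^{n-1}$. These sheaves are the error terms when $n=2$ and $\F_{\phi,1}$ extends the Steinberg representation.
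\item Irreducible parameters are studied in \cite{AL}, toral parameters in \cite{Ham}, and torsion coefficients in \cite{Ngu2}. Hansen and Mann \cite{HM} prove the categorical conjecture for $\GL_n$ assuming a compatibility with Eisenstein series; see also \cite{Cas} for generic parameters. We use no form of that conjecture.
\end{enumerate}
\end{remark}

\subsection{Hecke eigensheaves}

Eigensheaves whose eigenvalue is shifted by an Arthur $\SL_2$ are a familiar expectation in the geometric Langlands program \cite{BSV}. For the role of Arthur parameters in the present setting, see \cite{KS,Tam}.

\begin{corollary}\label{cor:eigen}
Let $\psi$ be generic. The semisimple perverse sheaf $\mathcal G_\psi=\bigoplus_\chi\F_{\psi,\chi}\otimes\chi^\vee$ satisfies
\[
T_V\mathcal G_\psi\simeq\mathcal G_\psi\boxtimes\bigoplus_jV_j(-\tfrac j2)[-j]
\]
for every $V$. Moreover, the stalk of $T_V\F_{\psi,\chi}$ at the trivial bundle is
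\[
\pi_{\psi,1}\boxtimes\bigoplus_j\Hom_{S_\psi}(\chi^\vee,V_j)(-\tfrac j2)[-j].
\]
\end{corollary}

Under Nguyen's hypothesis, the second formula is his description of the cohomology of local shtuka spaces \cite[\S8]{Ngu}. In general it is the analogous formula for intersection cohomology.

\subsection{Strategy of the proof}

We first filter the category of sheaves by nilpotent orbits, using the derived Satake equivalence, and show that the filtration is compatible with the perverse $t$-structure. The idea of combining derived Satake with Artin vanishing is due to F{\ae}rgeman and Raskin \cite{FR}, who treat the zero orbit for an algebraic curve. We replace their Whittaker averaging by convolution with tilting sheaves, whose exactness is an observation of Mirkovi\'c (cf. \cite{BBM}) and whose supports are known from \cite{Ost,Bez}. Our sheaves are not Zariski-constructible, so the rigid Artin vanishing of \cite{BM} does not apply. We prove the version that we need.

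We then locate each irreducible sheaf in the filtration. Cut $\psi$ into simpler pieces and take the Eisenstein series of their sheaves. In one order the result is bounded from above in the filtration, and in the opposite order it is bounded from below. A line bundle on the stack of parameters moves both into the cusp, where they are easy to compare. This reduces the theorem to $\psi=\Delta^m$, which we treat by a deformation argument.

\subsubsection*{Organization of the paper}
Section \ref{s:gen} collects facts on $\Bun_n$ and reduces to parameters on one line. Section \ref{s:artin} proves the vanishing theorem, and Section \ref{s:filt} constructs the filtration. Theorem \ref{thm:main} is proved in Section \ref{s:proof}, and the corollaries in Section \ref{s:eigen}.

\section*{Notation}
\begin{itemize}
\item We fix $k\simeq\mathbb C$, and hence half-integral Tate twists. Class field theory matches $|\cdot|$ with $k(1)$. The operator $T=T_{\std}$ raises the degree by one, as in \cite{Ngu}.
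\item Strata are ordered by their Harder--Narasimhan polygons, and $d_b$ is the codimension of the stratum $b$.
\item The functors $i_{b!}$, $i_b^*$ and the left adjoint $i_{b\sharp}$ of $i_b^*$ are renormalized as in \cite[Definition 1.1.1]{Han}. Thus $i_{b!}\pi$ sits in degree $d_b$.
\item ULA means universally locally acyclic. A sheaf on $\Bun_n$ is \emph{finite} if it is compact and ULA.
\end{itemize}

\section{Generalities on $\Bun_n$}\label{s:gen}

\subsection{Perverse sheaves}

The Fargues--Scholze parameter of $i_{b!}\pi$ is the semisimplification of the usual parameter of $\pi$, by \cite[\S IX.7]{FS} and \cite[Theorem 6.6.1]{HKW}. For a semisimple $\phi$, let $\D_\phi$ be the category of sheaves $A$ such that every $i_b^*A$ is bounded, with cohomology of finite length and of parameter $\phi$. It is stable under Hecke operators. Gluing along the strata gives the perverse $t$-structure \cite[Proposition 1.2.1]{Han}: we have $A\in\pD^{\leq0}$ if all $i_b^*A$ lie in degrees $\leq0$.

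A parameter is relevant for the automorphism group of a semistable bundle of slope $\lambda$ if and only if $\lambda\dim\Delta\in\Z$ for each irreducible summand $\Delta$. So the irreducible perverse sheaves in $\D_\phi$ are the $\F_{\psi,\chi}$ for which $\phi_\psi:=\bigoplus_j\std_j(-j/2)$ is isomorphic to $\phi$.

A \emph{constituent} of $A$ is an irreducible subquotient of some $\pH^j(A)$. Only finitely many constituents meet a given quasi-compact open substack. On such a substack, $T_VA$ depends only on the restriction of $A$ to a larger one. We can therefore argue by d\'evissage on constituents even when $A$ has infinite length.

\subsection{The spectral action}\label{ss:spectral}

Let $\Par_\phi$ be the base change of the stack of $L$-parameters $[Z^1(W,\Gh)/\Gh]$ to the completed local ring of its coarse space at $\phi$. Vector bundles on $\Par_\phi$ act on $\D_\phi$, and the tautological bundle $\V$ acts as $T$ \cite[\S X.1]{FS}.

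Complete $k[W]$ with respect to its ideals of finite codimension. For each irreducible representation $\rho$ of $W$, choose a primitive idempotent $\epsilon_\rho$ of this completion belonging to $\rho$. The rank of the bundle $\mathcal C_\rho=\epsilon_\rho\V$ is the multiplicity of $\rho$ in $\phi$. Applying Schur functors to the $\mathcal C_\rho$ gives a bundle $C_\chi$ for each $\chi\in\Irr(S_\phi)$.

The first Chern class of the line $\E'/\E$ on the Hecke stack $\{\E\subset\E'\}$ defines a $W$-equivariant map $T\to T(1)[2]$. We sum over the factors of tensor powers, pass to direct summands and twist by determinants. This gives the \emph{Lefschetz operator}
\[
\e:T_V\longrightarrow T_V(1)[2].
\]

\subsection{Eisenstein series}

Let $M=\GL_{n_1}\times\dots\times\GL_{n_r}$. Let $\Eis=\Eis_{P!}$ be the normalized Eisenstein functor of \cite{HHS}, where the first factor corresponds to the smallest subbundle. Let $\CT$ be its right adjoint, and let $\Eis^-$ be the functor for the opposite parabolic. We write $B_1\circ\dots\circ B_r$ for $\Eis(B_1\boxtimes\dots\boxtimes B_r)$; this product is associative. We use the following facts from \cite[Theorem 1.2.1, \S2]{HHS} and \cite{HI}.
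\begin{enumerate}
\item[(E1)] $\Eis$ preserves compact objects, and ULA objects supported on finitely many components. $\CT$ preserves ULA objects and is isomorphic to $\CT_{P^-!}$. The functor $\CT_{P!}$ preserves compactness on each component of $\Bun_M$.
\item[(E2)] A product of representations on semistable strata is their normalized parabolic induction if the slopes are equal. It is $i_{b!}$ of their tensor product if the slopes strictly decrease, and $i_{b\sharp}$ if they strictly increase. Here $b$ is the direct sum of the bundles.
\end{enumerate}
By Bernstein--Zelevinsky duality, (E1) implies that for compact $Q$ the functor $\RHom(Q,\Eis(-))$ is corepresented on each component by a compact object.

Let $\Bun_M^+$ be the open locus where all slopes of each bundle exceed all slopes of the next. Let $\Bun_M^-$ be the locus with the opposite inequalities.

\begin{lemma}\label{lem:cusp}
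\begin{enumerate}
\item $\Eis$ is fully faithful on each component of $\Bun_M^+$. The restriction of $\CT$ to $\Bun_M^+$ is left $t$-exact, and its restriction to $\Bun_M^-$ is right $t$-exact.
\item Let $\tau$ twist the $a$-th bundle by $\OO(\gamma_a)$, where $\gamma_1>\dots>\gamma_r$. Let $B$ be supported on one component and let $U\subset\Bun_M$ be a quasi-compact open substack. For $N\ll0$, we have $\CT\,\Eis^-(\tau^NB)\simeq\tau^NB$ on $\tau^NU$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a component of $\Bun_M^+$, the flag is part of the Harder--Narasimhan filtration. So $\Bun_P$ is locally closed in $\Bun_n$, and it has the same sheaves as that component. There $\Eis$ is extension by zero and $\CT$ is $!$-restriction, compatibly with the $t$-structures by (E2). In the same way, $\CT\simeq\CT_{P^-!}$ is $*$-restriction over $\Bun_M^-$. This proves (1).

For a bundle in $\tau^NU$, the gaps between the slopes of the blocks tend to infinity. Hence the only flag of the given ranks whose degrees are within a bounded distance of those of the Harder--Narasimhan flag is that flag itself. This proves (2).
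\end{proof}

Write $V|_{\widehat M}=\bigoplus_{\nu\in\Z^r}V(\nu)$ for the decomposition by central characters.

\begin{lemma}\label{lem:filt}
The sheaf $T_V\Eis(B)$ has a functorial finite filtration with graded pieces $\Eis(T_{V(\nu)}B)$. It is compatible with $\e$ and with the action of $W$. For $V=\std^{\otimes N}$ it is compatible with the action of $W^N\rtimes\mathfrak S_N$. Given $c_1\geq\dots\geq c_r$, we can order the pieces so that $\sum c_a\nu_a$ weakly increases from subobject to quotient.
\end{lemma}

\begin{proof}
This is the standard excision argument; see \cite[\S IX.7]{FS} and \cite[\S6]{Ham}. A flag in $\E$ induces a flag in any modification $\E'$ by saturation. Stratify the stack of flags and modifications by the change $\nu$ in the degrees of the graded pieces. The sums $\nu_1+\dots+\nu_a$ are upper semicontinuous, which gives the order. By base change, the stratum $\nu$ contributes the constant term of the Satake sheaf. This constant term is restriction to $\widehat M$, compatibly with fusion \cite[Chapter VI]{FS}. Finally, for one leg the line $\E'/\E$ is identified on each stratum with the same line for the graded piece that is modified. This gives the compatibility with $\e$.
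\end{proof}

In particular, a line bundle $\det\mathcal C_\rho$ commutes with $\Eis$, because only one graded piece contributes. By adjunction it also commutes with $\CT$.

\subsection{Reduction to one line}\label{ss:line}

The \emph{line} of an irreducible representation $\rho$ of $W$ is the set of its twists $\rho_w=\rho(-w/2)$ for $w\in\Z$.

\begin{proposition}\label{prop:lines}
Suppose that no line meets both $\phi_1=\phi_{\psi_1}$ and $\phi_2=\phi_{\psi_2}$. Then
\[
\F_{\psi_1,\chi_1}\circ\F_{\psi_2,\chi_2}\simeq\F_{\psi_1\oplus\psi_2,\,\chi_1\boxtimes\chi_2},
\]
and the same holds for the extensions by zero. The filtration of Lemma \ref{lem:filt} splits.
\end{proposition}

\begin{proof}
Call $\mathcal C_\rho^{\otimes d}\star i_{1!}\pi_{\rho,1}$, for $\rho$ irreducible and $d\in\Z$, a \emph{letter}. Call a product of letters a \emph{word}. We claim that every $i_{b!}\pi$ lies in the localizing subcategory generated by the words with the same parameter. By (E2) and induction on $n$, this holds unless $b$ is basic and $\pi$ is cuspidal. In that case the parameter is multiplicity free. Then $\mathcal C_\rho$ is an equivalence which permutes the words and changes the degree by one. So we may work in degree zero, where the cuspidal representations on the basic stratum are letters.

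Two letters on different lines commute up to isomorphism. In degree zero this is the irreducibility of parabolic induction, and the bundles $\mathcal C_\rho$ give the other degrees.

Let $\CT'$ be the component of $\CT$ of parameter $(\phi_1,\phi_2)$. The determinant of the $\phi_1$-part of $\V$ commutes with $\Eis$, $\Eis^-$ and $\CT'$, and on $\Bun_M$ it twists the first bundle by $\OO(1)$. Lemma \ref{lem:cusp} thus gives two facts for a finite sheaf $B$ of parameter $(\phi_1,\phi_2)$ on one component. First, $\CT'\Eis^-B\simeq B$. Second, the unit $B\to\CT'\Eis B$ is an isomorphism on the component of $B$.

If $B$ is an exterior product of words, then $\Eis B\simeq\Eis^-B$. So $\CT'\Eis B$ vanishes on the other components, and the unit is an isomorphism. Since all words can be reordered, $\Eis$ is an equivalence between the localizing subcategories generated by the words. It follows that $\Eis^-B\simeq\Eis B$ for every finite $B$.

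We may now sort semistable factors by slope. By (E2), $\Eis$ matches the sheaves $i_{b!}\pi$ on the two sides. These generate $\pD^{\leq0}$, so $\Eis$ is $t$-exact and matches their irreducible quotients. The splitting is given by the $\phi_1$-part and the $\phi_2$-part on each leg.
\end{proof}

It is therefore enough to prove Theorem \ref{thm:main} for one line. After twisting by an unramified character, we may assume:
\begin{enumerate}
\item[(L)] All constituents of $\phi$ are of the form $\rho_w$, where $\rho$ has finite image.
\end{enumerate}
We assume (L) from now on. The absolute values of the eigenvalues of Frobenius give \emph{weight} decompositions of $\V=\bigoplus_w\V_w$ and of every $T_V$. The representation $\rho_w$ has weight $w$, and $\e$ raises weights by $2$.

\section{An analogue of Artin vanishing}\label{s:artin}

\subsection{Vanishing on affinoids}

Let $C$ be an algebraically closed non-archimedean field of characteristic $p$, with value group $\mathbb R_{>0}$ and uncountable residue field $\kappa$. In this subsection the coefficients are a finite field of characteristic $\ell$. For a rank one point $x$ of a diamond over $C$, let $\delta(x)$ be the transcendence degree over $\kappa$ of the residue field of its valuation ring. This number is additive in fibrations and unchanged by pro-\'etale maps.

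By an \emph{affinoid} we mean an affinoid perfectoid space $X=\mathrm{Spa}(R,R^+)$ over $C$ which has \emph{coordinates}. These are elements $g_1,\dots,g_N\in R^+$ such that $R^+/R^{\circ\circ}$ is integral over $\kappa[g]$. Their existence means that $X$ is compactifiable, so it is inherited by affinoid perfectoid spaces \'etale over $X$ \cite[\S22]{Sch}. The map $g:X\to\B^N$ to the unit polydisc is proper. For $r\leq1$, let $X_{g<r}$ be the closed subset where all $|g_i|<r$. It is proper over $C$.

We use three standard facts.
\begin{enumerate}
\item[(a)] Pullback along a torsor under a pro-$p$ group is injective on cohomology.
\item[(b)] Cohomology turns cofiltered limits of spatial diamonds into colimits \cite[\S14]{Sch}. For an overconvergent complex, it is unchanged by passing to a spatial subdiamond with the same rank one points.
\item[(c)] Let $\mathrm{sp}$ be the specialization map of an admissible formal scheme. For any bounded below complex $F$ on the generic fibre, the stalk of $R\mathrm{sp}_*F$ at a closed point $y$ is the cohomology of the closed subset $\mathrm{sp}^{-1}(y)$ \cite[Theorem 3.5.8, Corollary 3.5.11]{Hub}.
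\end{enumerate}

\begin{definition}
A bounded overconvergent complex $A$ on an affinoid $X$ is \emph{tame} if, for every affinoid $U$ \'etale over $X$ and all coordinates $g$ on $U$, the map
\[
H^*(U_{g<1},A)\longrightarrow\prod_{r<1}H^*(U_{g<r},A)
\]
is injective.
\end{definition}

A \emph{chart} of a diamond $Y$ is a map from an affinoid to $Y$ which is a finite composite of separated \'etale maps and pro-$p$ torsors.

\begin{lemma}\label{lem:ula}
Let $Y$ be a locally spatial diamond, separated and cohomologically smooth over $C$. A bounded ULA complex $A$ on $Y$ is tame on every chart.
\end{lemma}

\begin{proof}
Let $U$ and $g$ be as in the definition. By induction on the length of the composite, $U=\varprojlim U_\alpha$, where the $U_\alpha$ are spatial and \'etale over $Y$ and the transition maps are finite \'etale of $p$-power degree. By compactness, $|p_1^*g_i-p_2^*g_i|\leq1/2$ on $U\times_{U_\alpha}U$ for large $\alpha$. So the sets $U_{g<r}$ for $1/2<r\leq1$ come from closed subsets $Z_r\subset U_\alpha$, with quasi-compact complements $V_r$. By properness, $H^*(U_{g<r},A)$ is the union over $\alpha$ of the groups $H^*_c(Z_r,A)$.

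The dual of $R\Gamma_c(Z_r,A)$ is the fibre of $R\Gamma(U_\alpha,\mathbb DA)\to R\Gamma(V_r,\mathbb DA)$. The Verdier dual $\mathbb DA$ is ULA, hence overconvergent \cite[\S IV.2]{FS}. The sets $V_1$ and $\bigcap_{r<1}V_r$ have the same rank one points. By (b), $H^*_c(Z_1,A)^\vee$ is the colimit of the $H^*_c(Z_r,A)^\vee$. This implies the injectivity.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $A$ be tame on $X$ and let $X\to\B^d$ be a map. Let $C'$ be the completed algebraic closure of the field of the Gauss point of $\B^d$. Then $A$ is tame on the fibre $X'$ of $X$ over $C'$.
\end{lemma}

\begin{proof}
Let $\mathfrak V$ run through the affine \'etale neighbourhoods of the generic point of the formal affine space, and put $\eta^{\rm nr}=\varprojlim\mathfrak V_\eta$. The value group is divisible, so $\mathrm{Spa}\,C'\to\eta^{\rm nr}$ is a pro-$p$ torsor.

Let $U'$ be an affinoid \'etale over $X'$, with coordinates $g$. Let $\xi\in H^*(U'_{g<1},A)$ vanish on all $U'_{g<r}$. After a small perturbation of $g$, these data descend to an affinoid $U$ \'etale over $X\times_{\B^d}\mathfrak V_\eta$, with $U'$ a pro-$p$ torsor over $U\times_{\mathfrak V_\eta}\eta^{\rm nr}$. Finitely many integrality relations also descend. So we may assume that $g$, together with generators of $\OO(\mathfrak V)$, gives coordinates on $U$.

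By (a) and (b), for each rational $r<1$ the class $\xi$ vanishes on $U_{g<r}$ over some non-empty \'etale $\mathfrak V_r\to\mathfrak V$. As $\kappa$ is uncountable, some closed point $y$ of $\mathfrak V$ lies in the image of every $\mathfrak V_r$. Choose generators $t$ of $\OO(\mathfrak V)$ vanishing at $y$. The set $\{|t|<r\}$ lifts to $\mathfrak V_r$, so $\xi$ vanishes on $U_{(g,t)<r}$. By tameness it vanishes on $U_{(g,t)<1}$. By (c) and proper base change, it vanishes over an \'etale neighbourhood of $y$. Hence it vanishes on $U'_{g<1}$.
\end{proof}

\begin{proposition}\label{prop:artin}
Let $A$ be tame on an affinoid $X$. Suppose that the stalk of $A$ at every rank one point $x$ lies in degrees $\leq m-\delta(x)$. Then $H^i(X,A)=0$ for $i>m$.
\end{proposition}

\begin{proof}
We fix a lower bound for the degrees of $A$ and use induction on $m$, for all $C$ at once. For $m\ll0$ we have $A=0$. Let $i>m$, and let $U$ be a rational subset of $X$.

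\textbf{Step 1.} \emph{Let $g$ be coordinates on $U$. A non-zero class in $H^i(U,A)$ is non-zero on $U_{g-a<r}$ for some $a\in\OO_C^N$ and $r<1$.}

Put $\mathcal N=R\mathrm{sp}_*Rg_*A$ on $\A^N_\kappa$. Let $y$ be a point of dimension $d\geq1$, and choose $d$ coordinates that are algebraically independent at $y$. The stalk $\mathcal N_y$ is a colimit of complexes $R\Gamma(U_1\times_{\B^d}\eta^{\rm nr},A)$, for affinoids $U_1$ \'etale over $U$. On the fibre over $C'$, the function $\delta$ drops by $d$. By (a), Lemma \ref{lem:generic} and induction, $\mathcal N_y$ lies in degrees $\leq m-d$.

Artin's theorem for torsion sheaves on $\A^N_\kappa$ now shows that $\tau^{\leq m}\mathcal N$ has no cohomology above degree $m$. The complex $\tau^{>m}\mathcal N$ is supported at closed points. So $H^i(U,A)$ embeds in the product of the stalks at closed points. We conclude by (c) and tameness.

\textbf{Step 2.} \emph{Let $f\in\OO(U)$. A class $\xi\in H^i(U,A)$ which vanishes on $\{|f|\leq1\}$ and on $\{|f|\geq1\}$ is zero.}

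Suppose not, and consider the closed discs $D$ of positive radius such that $\xi\neq0$ on $f^{-1}(D)$. By (b), $\xi$ is non-zero on the preimage of the intersection of any chain of such discs. The rank one points of this intersection form either a disc of positive radius or a single point. In the second case $|f|$ is constant on the rank one points of the preimage, so $\xi$ vanishes there, which is absurd. By Zorn's lemma there is a minimal disc $D$. Apply Step 1 to $f^{-1}(D)$, with the coordinate of $D$ among the $g_i$. We obtain a smaller disc, a contradiction.

\textbf{Step 3.} The field of a rank one point $x$ has divisible value group, so its $\ell$-cohomological dimension is at most $\delta(x)$. By (b), a class in $H^i(X,A)$ vanishes locally on $X$. Every open cover can be refined by iterating covers as in Step 2, by Tate's reduction \cite[\S2.4]{KL}. So the class is zero.
\end{proof}

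\subsection{Right $t$-exact kernels}

Choose an untilt of $C$ over $E$, with corresponding point $\infty$ of the curve. Let $\Sph$ be the convolution category of ULA $k$-complexes with bounded support on the local Hecke stack at $\infty$. It is generated by the Satake sheaves $\IC_V$. It acts on sheaves on $\Bun_n$, and $\IC_V$ acts as $T_V$ \cite[\S\S VI.6, VII.5, IX.2]{FS}. We denote this action by $\star$ as well.

Let $j_\mu$ be the inclusion of the stratum of type $\mu$, let $P_\mu\subset\GL_n$ be the parabolic subgroup of $\mu$, and put $D_\mu=\dim\Gr_\mu+\dim P_\mu$.

\begin{proposition}\label{prop:kernel}
Let $\K\in\Sph$. Suppose that, for every $\mu$, the space $\Ext^*(j_{\mu!}k,\K)$ is finite-dimensional and lies in degrees $\leq-D_\mu$. Then $\K\star-$ is right $t$-exact on $\D_\phi$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} A modification $\E\dashrightarrow\E'$ of type $\mu$ induces a filtration of the fibre $\E'_\infty$. Let $f$ be the $P_\mu$-torsor of bases adapted to it, and put $\mathcal J_\mu=j_{\mu*}f_*k[D_\mu]$. The stratum is the classifying stack of a connected group, and $f_*k$ has one-dimensional equivariant cohomology. So $\K$ is an iterated extension of objects $\mathcal J_\mu[i]$ with $i\geq0$.

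It suffices to bound the stalks of $\mathcal J_\mu\star A$ for $A=i_{b'!}\pi$ with $\pi$ irreducible. By (L), $\pi$ has an admissible lattice. The kernel $\mathcal J_\mu$ is defined integrally and preserves ULA sheaves. So the invariants of each stalk under an open pro-$p$ subgroup form a perfect complex over a ring of integers. By Nakayama's lemma, we may work with finite coefficients.

\textbf{Step 2.} Fix $b$ and an open pro-$p$ subgroup $K\subset G_b(E)$. Let $\widetilde{\mathcal M}_b$ be the space of filtered bundles $\E'$ whose graded pieces are identified with the isoclinic summands $\mathcal G_a$ of $\E_b$, in the order of increasing slopes. The $K$-invariants of the stalk of a sheaf at $b$ are its cohomology on $\widetilde{\mathcal M}_b/K$ \cite[\S V.4]{FS}.

Let $Y$ parametrize, over $C$, a point $\E'$ of $\widetilde{\mathcal M}_b$, a modification $\E\dashrightarrow\E'$ of type $\mu$ and an adapted basis of $\E'_\infty$. The group $K$ acts freely on $Y$. The map $\alpha:Y/K\to\Bun_{n,C}$ given by $\E$ is cohomologically smooth, so $\alpha^*A$ is ULA. Exterior product with the ULA sheaf $A$ commutes with $*$-pushforward in the other variable \cite[Proposition IV.2.19]{FS}. Hence the $K$-invariants of the stalk of $\mathcal J_\mu\star A$ at $b$ are $R\Gamma(Y/K,\alpha^*A)[D_\mu]$. We have to show that
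\begin{equation}\label{eq:van}
H^i(Y/K,\alpha^*A)=0\qquad\text{for }i>m:=d_b+D_\mu .
\end{equation}

\textbf{Step 3.} The space of sections of a bundle with non-negative slopes and degree $d$ is pro-\'etale over a product of $d$ affine lines. So the maximum of $\delta$ on it is $d$.

Let $Y'$ be the fibre of $Y$ over the geometric point $\E_{b'}$. To give a point of $Y'$, we choose a point of $\Gr_\mu$, an adapted basis, and then successive embeddings of the $\mathcal G_a$ in quotients of $\E'$. These embeddings are sections of bundles with non-negative slopes, of total degree $d_b$. Thus $\delta\leq m$ on $Y'$.

The space $Y'$ is a torsor over the stratum of type $b'$ of $Y$, under the automorphism group of $\E_{b'}$. The maximum of $\delta$ on this group is $d_{b'}$. So $\delta\leq m-d_{b'}$ on the support of $\alpha^*A$. As $A$ sits in degree $d_{b'}$, Lemma \ref{lem:ula} and Proposition \ref{prop:artin} show that $\alpha^*A$ has no cohomology above degree $m$ on any chart of $Y$.

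\textbf{Step 4.} We claim that every quasi-compact open subset of $Y$ has a finite tower of pro-$p$ torsors which factors through a chart. This property passes from a base to a torsor over it, provided that the group has the property and that the torsor is trivial over affinoids. Indeed, one takes products of charts.

Now $Y$ is a tower of such torsors. First, $\widetilde{\mathcal M}_b$ is a tower of torsors under Banach--Colmez spaces $H^1(\OO(-\lambda))$ with $\lambda>0$ \cite[\S V.3]{FS}. Next comes the $\GL_n$-torsor of bases of $\E'_\infty$, which is an extension of trivial bundles. Finally, the lattices of type $\mu$ with a given filtration form a tower of torsors under affine spaces.

It remains to check the property for these groups. The affine line over an untilt is the quotient of the perfectoid open disc $H^0(\OO(1))$ by $E$. Embedding $\OO(-\lambda)$ in a trivial bundle with cokernel at distinct points writes $H^1(\OO(-\lambda))$ as a product of affine lines modulo an $E$-vector space. So both are quotients of a perfectoid open polydisc by a finite-dimensional $E$-vector space. The closed polydiscs in it are pro-$p$ torsors over their images, which exhaust the quotient. For $\GL_n\subset\A^{n^2}$ we use the rational subsets $\{|\det|\geq r\}$. This proves the claim.

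By (a) and Step 3, a class in \eqref{eq:van} vanishes on every quasi-compact open subset of $Y/K$. The cohomology groups of these subsets are finite, because $\alpha^*A$ is ULA. So there is no $\varprojlim^1$ term, and the class is zero.
\end{proof}

\section{The filtration by the Arthur $\SL_2$}\label{s:filt}

\subsection{The derived Satake equivalence}

Let $\mathsf S=k[\mathfrak{gl}_n]$, with linear forms in degree $2$. By \cite[Corollary VI.6.7]{FS} and \cite{Ban}, $\Sph$ is monoidally equivalent to the spherical category of the classical affine Grassmannian. By \cite{BF}, it is thus equivalent to the category of $\Gh$-equivariant perfect dg $\mathsf S$-modules, with $\IC_V$ corresponding to $V\otimes\mathsf S$.

Each $\K\in\Sph$ therefore has a support in $\mathfrak{gl}_n$. Let $x$ be the tautological element of $\mathfrak{gl}_n$. The group $\Ext^2(\IC_\std,\IC_\std)$ is spanned by $x$ and $\tr\,x$. The second class is a multiple of the Chern class of $\det\E_\infty$, and acts by zero because $H^2(\Bun_1,k)=0$. After rescaling $x$, the operator $\e$ on $T_V$ is the action $x_V$ of $x$ on $V$.

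The letter $h$ denotes the neutral element of an $\mathfrak{sl}_2$-triple, up to conjugacy, and $\Orb_h$ is its nilpotent orbit. Let $|V|_h$ be the largest eigenvalue of $h$ on $V$. Then $h'\leq h$ means that $|V|_{h'}\leq|V|_h$ for all $V$. Put
\[
Z_h=\bigcup_{h'\leq h}\Orb_{h'}=\{x\mid x_V^{|V|_h+1}=0\text{ for all }V\},\qquad\partial Z_h=Z_h\setminus\Orb_h .
\]
Let $V^h$ be the irreducible representation of highest weight $h$. The two extreme eigenspaces of $h$ on it are lines, and $|V^h|_{h'}<|V^h|_h$ for $h'<h$. So $\partial Z_h$ is cut out in $Z_h$ by $x_V^{|V|_h}=0$, where $V$ is any positive tensor power of $V^h$.

\begin{lemma}\label{lem:growth}
Let $N$ be a finitely generated graded equivariant $\mathsf S$-module, and let $I$ be a set of neutral elements. If $N$ is supported on $\bigcup_{h\in I}Z_h$, there is a constant $c$ such that $(V\otimes N)^{\Gh}$ lies in degrees $\leq\max_{h\in I}|V|_h+c$ for all $V$. Conversely, such a bound implies that $x_V^j=0$ on the support of $N$ whenever $j>\max_{h\in I}|V|_h$.
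\end{lemma}

\begin{proof}
For the first statement we reduce by d\'evissage to the ring of functions on an orbit closure. For $e\in\Orb_h$, the space $(V\otimes k[\Orb_h])^{\Gh}$ consists of the invariants of the centralizer of $e$ in $V$, graded by $h$. For the converse, the entries of a high tensor power of $x_V^j$ kill any given element of $N$ for degree reasons.
\end{proof}

Apply this to the endomorphism module of a kernel $\K$ supported on $Z_h$. We get a constant $c$ such that, for all $V$,
\begin{equation}\label{eq:nilp}
\e^j=0\text{ on }\IC_V\star\K\quad\text{for }j>|V|_h+c .
\end{equation}

\subsection{Kernels attached to nilpotent orbits}

\begin{proposition}\label{prop:K}
For every $h$ there are $\K_h\in\Sph$ and a map $\varepsilon:\K_h\to1$ such that:
\begin{enumerate}
\item the map $\K_h\star\varepsilon$ has a section;
\item the support of $\K_h$ is $Z_h$;
\item the functor $\K_h\star T_V[\,|V|_h]$ is right $t$-exact on $\D_\phi$ for every $V$.
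\end{enumerate}
\end{proposition}

\begin{proof}
We work on the complex affine Grassmannian, in the category $D_{(I)}$ of complexes constructible along the Iwahori orbits. Let $\Delta_w$ and $\nabla_w$ be the standard and costandard sheaves.

By \cite{ABG}, the perverse sheaves on the neutral component form the principal block of the quantum group at a root of unity. Convolution with $\IC_V$ corresponds to tensor product with the Frobenius twist of $V$. By \cite{Ost,Bez}, each $\overline{\Orb}_{h'}$ is the support variety of a tilting object $\mathcal T_{h'}$ of this block. This means that the graded representation $N$ defined by
\[
(V\otimes N)^{\Gh}=\Ext^*(\mathcal T_{h'},\mathcal T_{h'}\star\IC_V)
\]
is a finitely generated module over the cohomology ring of the small quantum group, with support $\overline{\Orb}_{h'}$. Put $\mathcal T=\bigoplus_{h'\leq h}\mathcal T_{h'}$.

The functor $\mathcal T\star-:\Sph\to D_{(I)}$ has a left adjoint $\mathsf L$ and a right adjoint $\mathsf R$. Up to shift, they send $\mathcal T'$ to the $!$-integral and the $*$-integral of $\mathbb D\mathcal T\boxtimes\mathcal T'$ along a torus torsor over the affine flag variety. The integrand is unipotently monodromic, so the two differ by a shift. For the unit sheaves they are the homology and the cohomology of $\GL_n$. Hence $\mathsf L\simeq\mathsf R[n^2]$. Let $\K_h=\mathsf L(\mathcal T)$ and let $\varepsilon$ be the counit. Then (1) is a triangle identity.

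The cohomology of $\mathsf R(\mathcal T)$ is a finitely generated $\mathsf S$-module. As a graded representation, it is given by the formula above for $\mathcal T$. By Lemma \ref{lem:growth}, the graded character of a module decides whether its support lies in $Z_{h'}$, and whether it lies in $\partial Z_{h'}$. So the support of $\K_h$ lies in $Z_h$ and contains $\Orb_{h'}$ for every $h'\leq h$. This is (2).

Represent $\mathcal T\star\IC_V$ by a minimal complex of tilting sheaves \cite{BBM}. By Verdier self-duality it occupies an interval of degrees $[-a(V),a(V)]$, and its two end terms are isomorphic. This isomorphism is a chain map of degree $2a(V)$, and by minimality it is not null-homotopic. So
\[
\Ext^{2a(V)}(\mathcal T,\mathcal T\star\IC_{V\otimes V^\vee})\neq0 .
\]
It follows that $2a(V)\leq a(V\otimes V^\vee)$, and also that $2a(V)\leq2|V|_h+c$ by Lemma \ref{lem:growth}. Iterating $V\mapsto V\otimes V^\vee$ gives $a(V)\leq|V|_h$. Hence $\mathcal T'=\mathcal T\star\IC_V[\,|V|_h]$ is an extension of objects $\nabla_w[i]$ with $i\geq0$.

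The sheaf $j_{\mu!}k$ is an extension of objects $\Delta_w[-i]$, where $i$ is the dimension of an Iwahori orbit in $\Gr_\mu$. So $i\geq\dim\Gr_\mu-\dim\GL_n/P_\mu=D_\mu-n^2$. A convolution of standard sheaves is an extension of objects $\Delta_w[-i']$ with $i'\geq0$. Therefore
\[
\Ext^*\bigl(j_{\mu!}k,\K_h\star\IC_V[\,|V|_h]\bigr)=\Ext^*\bigl(\mathcal T\star j_{\mu!}k,\mathcal T'[n^2]\bigr)
\]
is finite-dimensional and lies in degrees $\leq-D_\mu$. Now (3) follows from Proposition \ref{prop:kernel}.
\end{proof}

Let $\ker\K_h\subset\D_\phi$ be the category of sheaves killed by $\K_h$. It is stable under $\Sph$.

\begin{lemma}\label{lem:serre}
A sheaf lies in $\ker\K_h$ if and only if all its constituents do. If $\K_h\star A\in\pD^{\leq0}$, then ${}^p\tau^{>0}A\in\ker\K_h$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:K}(1), $B$ lies in $\ker\K_h$ as soon as $\varepsilon_B:\K_h\star B\to B$ is zero. Let $A\in\ker\K_h$, and let $B\to A\to B'$ be a triangle with $B\in\pD^{\leq0}$ and $B'\in\pD^{\geq0}$. Then $\varepsilon_B$ factors through $B'[-1]$. It vanishes because $\K_h\star B\in\pD^{\leq0}$. So the kernel is stable under truncation and under perverse subobjects and quotients. The converse is d\'evissage.

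For the last statement, put $B={}^p\tau^{>0}A$. Then $\K_h\star B\in\pD^{\leq0}$, so again $\varepsilon_B=0$.
\end{proof}

We define
\[
\D_h=\bigcap_{h'\not\geq h}\ker\K_{h'},\qquad\overline\D_h=\D_h/(\D_h\cap\ker\K_h).
\]
By Lemma \ref{lem:serre}, both categories inherit the perverse $t$-structure.

\subsection{Exactness of the spectral action}

For a compact sheaf $Q$ and $A\in\D_\phi$, define an equivariant dg $\mathsf S$-module $\mathbf N(Q,A)$ by
\[
(\K\otimes_{\mathsf S}\mathbf N(Q,A))^{\Gh}=\RHom(Q,\K\star A).
\]
A perfect module with support $Z$ kills a dg module if and only if the local cohomology $R\Gamma_Z$ does \cite[\S5]{BIK}. Therefore
\begin{equation}\label{eq:local}
A\in\ker\K_h\iff R\Gamma_{Z_h}\mathbf N(Q,A)=0\text{ for all }Q .
\end{equation}

Through the spectral action, the cohomology of $\mathbf N(Q,A)$ is also a module over the functions on $Z^1(W,\Gh)$. The two module structures commute, since they can be computed on different tensor factors. As $\e$ is $W$-equivariant, the module is supported on the \emph{compatible pairs} $(\varphi,x)$. These consist of a parameter $\varphi$ with semisimplification $\phi$ and a $W$-map $x:\varphi\to\varphi(1)$.

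For such a pair, let $s\in\mathfrak{gl}_n$ define the weight grading, so that $[s,x]=2x$. We complete $x$ to an $\mathfrak{sl}_2$-triple whose neutral element $h_x$ commutes with $s$. Then $s-h_x$ centralizes the triple, and hence
\begin{equation}\label{eq:trace}
\tr(sh_x)=\tr(h_x^2),\qquad\tr((s-h_x)^2)=\tr(s^2)-\tr(h_x^2).
\end{equation}

\begin{proposition}\label{prop:exact}
Let $\mathcal W$ be the bundle on $\Par_\phi$ attached to a representation of $\prod_w\GL(\V_w)$. Suppose that $h_x$ acts on its fibre by the scalar $m$, for every compatible pair with $x\in\Orb_h$. Then $\mathcal W[m]$ acts $t$-exactly on $\overline\D_h$.
\end{proposition}

\begin{proof}
The dual bundle gives the adjoint functor, so it suffices to prove right $t$-exactness. Let $A\in\D_h\cap\pD^{\leq0}$. Let $Q$ corepresent $B\mapsto(i_b^*(\K_h\star B))^K$, for a stratum $b$ and a compact open subgroup $K$. Let $N$ be the cohomology of $\mathbf N(Q,A)$. It is killed by a power of the ideal $J$ of $Z_h$. By Proposition \ref{prop:K}(3),
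\begin{equation}\label{eq:bound}
(V\otimes N)^{\Gh}\text{ lies in degrees }\leq|V|_h\text{ for all }V .
\end{equation}
By Lemma \ref{lem:serre}, we have to show that $\RHom(Q,\mathcal W\star A)$ lies in degrees $\leq m$.

Fix $e\in\Orb_h$ with neutral element $h$. Its centralizer is $H\ltimes U$, with $H$ reductive, and $h$ has weights $\geq1$ on $\mathfrak u=\mathrm{Lie}\,U$. Let $N'$ be one of the modules $J^aN/J^{a+1}N$; it also satisfies \eqref{eq:bound}. Combining the grading with the action of $h$ gives a grading of the fibre $N'_e$. Under it, the fibre of $V\otimes\mathsf S$ is graded by the eigenvalues of $h$.

\textbf{Step 1.} \emph{The fibre $N'_e$ lies in degrees $\leq0$.} We may assume that $N'$ is finitely generated. Let $d$ be the top degree of $N'_e$; the group $U$ fixes that part. Every irreducible representation of $H$ occurs in the top eigenspace of $h$ on some $V$. So $V\otimes N'$ has a non-zero invariant section over $\Orb_h$ of degree $|V|_h+d$. Tensor it with a high tensor power of $x_{V'}^{|V'|_h}$, where $V'=V^h$. This function vanishes on $\partial Z_h$, so the product extends to $Z_h$. Each factor adds $|\End\,V'|_h$ to the degree. Now \eqref{eq:bound} gives $d\leq0$.

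\textbf{Step 2.} Write $\mathcal W$ as the image of an idempotent $\epsilon$ on some $V$, equivariant for $\prod_w\GL(\V_w)$. The cohomology of $\mathbf N(Q,\mathcal W\star A)$ is $\epsilon(V\otimes N)$. \emph{We claim that $\epsilon(V\otimes N'_e)$ lies in degrees $\leq m$.}

After filtering $N'_e$, we may assume that it is a module on the reduced scheme of parameters compatible with $e$. At each point of that scheme, $\epsilon$ kills the sum $V_{>m}$ of the eigenspaces of $h$ above $m$, because this subspace does not depend on the triple containing $e$. By Step 1, an element of $V\otimes N'_e$ of degree $>m$ lies in $V_{>m}\otimes N'_e$. This proves the claim.

\textbf{Step 3.} By \eqref{eq:local}, $\mathbf N(Q,\mathcal W\star A)$ equals its own sections over the complement of $\partial Z_h$. So there is a spectral sequence converging to $\Ext^*(Q,\mathcal W\star A)$, whose terms are filtered by subquotients of
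\[
H^i(\Orb_h,\epsilon(V\otimes N'))^{\Gh}=H^i(H\ltimes U,\epsilon(V\otimes N'_e)).
\]
This group is a subquotient of $\bigwedge^i\mathfrak u^\vee\otimes\epsilon(V\otimes N'_e)$, so it lies in internal degrees $\leq m-i$. The total degree is at most $m$.
\end{proof}

The irreducible summands of $\psi$ have the form $\rho_c\boxtimes\mathrm{Sym}^{l-1}$. We call $c$ the \emph{centre} and $l$ the \emph{length}. We say that $\psi$ is \emph{concentric} if all its summands have the same centre $c$. In that case, for $V$ of central degree $d$, let $T_V^{(j)}$ be the summand of $T_V$ of weight $cd+j$. It vanishes for $|j|>|V|_{h_\psi}$.

\begin{corollary}\label{cor:conc}
Let $\psi$ be concentric, $\phi=\phi_\psi$ and $h=h_\psi$.
\begin{enumerate}
\item Every other $\psi'$ with $\phi_{\psi'}=\phi$ has $h_{\psi'}<h$. Moreover $\D_h=\overline\D_h=\bigcap_{h'<h}\ker\K_{h'}$.
\item The functor $T_V^{(j)}[j]$ is $t$-exact on $\D_h$.
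\item If the $i$-th power of the raising operator of $\mathfrak{sl}_2$ maps $V_j$ bijectively to $V_{j+2i}$, then $\e^i:T_V^{(j)}\to T_V^{(j+2i)}(i)[2i]$ is an isomorphism on $\D_h$.
\end{enumerate}
\end{corollary}

\begin{proof}
For a compatible pair, $s$ is conjugate to $c+h$. So $x\in Z_h$, and by \eqref{eq:trace} we have $x\in\Orb_h$ only if $s=c+h_x$. With \eqref{eq:local}, this gives (1). Part (2) follows from Proposition \ref{prop:exact}. The map in (3) is bijective at every compatible pair with $x\in\Orb_h$. So the modules attached to its cone are supported on $\partial Z_h$, and they vanish by \eqref{eq:local}.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{Some preliminary computations}

Write $\psi=\psi_1\oplus\dots\oplus\psi_r$, where the $\psi_a$ are concentric with centres $c_1\geq\dots\geq c_r$. Put $h=h_\psi$ and $h_a=h_{\psi_a}$, and let $M$ be the corresponding Levi subgroup. Let $\CT_\psi$ be the direct summand of $\CT$ of parameter $(\phi_{\psi_a})_a$.

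\begin{proposition}\label{prop:QR}
\begin{enumerate}
\item $\CT_\psi$ kills $\ker\K_h$.
\item If $A\in\D_h$, every constituent of $\CT_\psi A$ is an exterior product of objects of the $\D_{h_a}$.
\item If $B$ is an exterior product of objects of the $\D_{h_a}$, each supported on one component, then $\Eis^-B\in\D_h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be a finite sheaf of parameter $(\phi_{\psi_a})_a$, and put $v=|V|_h$. By Lemma \ref{lem:filt}, $T_V\Eis B$ is built from pieces $\Eis(T^{(j)}_{V(\nu)}B)$ with $|j|\leq v$. Such a piece has weight $j+\sum c_a\nu_a$. Within a given weight, the pieces with larger $j$ therefore come first.

So $T_V\Eis B$ has a decreasing filtration $F^j$ by the value of $j$, and $\e$ maps $F^j$ to $F^{j+2}[2]$. It follows that $\e^{v+1}=0$. If the extreme eigenspaces of $h$ on $V$ are lines, each extreme graded piece comes from a single $\nu$, the same for both. In that case $\e^v$ factors through $\Eis$ applied to
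\begin{equation}\label{eq:extreme}
\e^v:T_V^{(-v)}B\longrightarrow T_V^{(v)}B[2v].
\end{equation}

The vanishing of $\e^{v+1}$ shows that $\mathbf N(\Eis B,A)$ is supported on $Z_h$. Now (1) follows from \eqref{eq:local}.

For (2), let $h'<h_a$. Let $B$ be obtained by applying the dual of $\K_{h'}$ to the $a$-th factor of a finite exterior product. Replacing $h_a$ by $h'$ makes $h$ strictly smaller. By \eqref{eq:nilp}, the map \eqref{eq:extreme} vanishes when $V$ is a high tensor power of $V^h$. So $\mathbf N(\Eis B,A)$ is supported on $\partial Z_h$, and it vanishes by \eqref{eq:local}. This means that $\K_{h'}$, acting on the $a$-th factor, kills $\CT_\psi A$. We conclude by Lemma \ref{lem:serre}, whose proof applies on $\Bun_M$, and Corollary \ref{cor:conc}(1).

For (3), let $h'\not\geq h$. The inequality fails at a vertex of the polygon of $h$. So there is an exterior power $V'$ of $\std$ such that $|V'|_{h'}<|V'|_h$ and the extreme eigenspaces of $h$ on $V'$ are lines. Let $V$ be a high tensor power of $V'$. For $\Eis^-$ the order of the filtration is reversed, and we obtain maps
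\[
\Eis^-(T_V^{(-v)}B)\to T_V\Eis^-B\xrightarrow{\ \e^v\ }T_V\Eis^-B[2v]\to\Eis^-(T_V^{(v)}B)[2v].
\]
The composite is $\Eis^-$ of \eqref{eq:extreme}, which is an isomorphism by Corollary \ref{cor:conc}(3). By \eqref{eq:nilp}, the middle map becomes zero after applying $\K_{h'}$. So $\K_{h'}$ kills $\Eis^-(T_V^{(v)}B)$. This suffices, because $T_V^{(v)}$ is the action of a line bundle on each factor and is therefore invertible.
\end{proof}

\begin{lemma}\label{lem:detect}
Suppose that the $\psi_a$ have no summand in common, and write $\chi=\boxtimes\chi_a$. There is a non-zero map
\[
\boxtimes_a\,i_{b_{\chi_a}!}\pi_{\psi_a,\chi_a}\longrightarrow\CT_\psi\F_{\psi,\chi}.
\]
Consequently, if $\F_{\psi,\chi}\in\D_{h'}$, then $h_\psi\geq h'$.
\end{lemma}

\begin{proof}
Let $Q$ be the Eisenstein series of the source. It is a product of representations on semistable strata. The polygon of an extension lies below that of the direct sum, so $Q$ is supported on the strata $\leq b_\chi$. By (E2), exchanging two adjacent factors with different slopes changes $Q$ only on smaller strata. So $i_{b_\chi}^*Q$ is the parabolic induction of $\boxtimes\pi_{\psi_a,\chi_a}$.

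The exponents $-c_a/2$ weakly increase. Aubert--Zelevinsky duality is an exact covariant functor which reverses the order of induction \cite{BBK}. So this representation is the dual of a standard module, and it has $\pi_{\psi,\chi}$ as a quotient. This gives a non-zero map $Q\to\F_{\psi,\chi}$.

By Proposition \ref{prop:QR}(1), $\K_{h_\psi}$ does not kill $\F_{\psi,\chi}$. The last statement follows.
\end{proof}

\subsection{The base case}\label{ss:base}

Let $\psi=\Delta^m$ with $\Delta=\rho_c\boxtimes\mathrm{Sym}^{l-1}$, and put $H=S_\psi=\GL_m$. For a dominant weight $\lambda$, let $\chi_\lambda$ be the irreducible representation of $H$ and put $\F_\lambda=\F_{\psi,\chi_\lambda}$. By Lemma \ref{lem:detect} and Corollary \ref{cor:conc}(1), every irreducible perverse sheaf in $\D_h$ is one of the $\F_\lambda$.

Let $\mathcal C=\mathcal C_{\rho_{c+l-1}}$, a bundle of rank $m$. For a representation $\chi$ of $H$ of central degree $d$, put $\chi\star A=\chi(\mathcal C)\star A[(l-1)d]$. By Corollary \ref{cor:conc}(2), this action is $t$-exact on $\D_h$.

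\begin{proposition}\label{prop:base}
All $\F_\lambda$ lie in $\D_h$, and $\chi_\lambda\star\F_0\simeq\F_\lambda$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the case $m=1$.} Here $\std\star-$ is an equivalence which raises the degree by one. So it suffices to show that $\D_h\neq0$. This is clear for $l=1$.

For $l\geq2$ we use the compactly supported cohomology of the Lubin--Tate tower. Its part of parameter $\phi$ has top degree $n+l-2$, by \cite[Th\'eor\`eme 2.3.5]{Boy} and \cite[\S4]{Dat}. So there is an irreducible $\pi$ of parameter $\phi$ such that the stalk of $Ti_{1!}\pi$ at $\OO(1/n)$ is non-zero in degree $l-1$.

Put $A={}^p\tau^{\geq l-1}Ti_{1!}\pi\neq0$. By Proposition \ref{prop:K}(3) and Lemma \ref{lem:serre}, $\K_{h'}$ kills $A$ whenever $|\std|_{h'}\leq l-2$. In a compatible pair with $x^{l-1}\neq0$, the map $x^{l-1}$ has rank $\dim\rho$, and so $x\in\Orb_h$. By \eqref{eq:local}, $A\in\D_h$.

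\textbf{Step 2: triangularity.} Let $\Sigma_d$ be the sheaf of degree $d$ from Step 1. For $\nu\in\Z^m$, put $R_\nu=\Sigma_{\nu_1}\circ\dots\circ\Sigma_{\nu_m}$. It lies in $\D_h$ by Proposition \ref{prop:QR}(3). For dominant $\lambda$, the sheaf $R_\lambda$ is supported on the strata $\geq b_{\chi_\lambda}$, and by (E2) its stalk at $b_{\chi_\lambda}$ is $\pi_{\psi,\chi_\lambda}$. So $\F_\lambda$ occurs once in $R_\lambda$, in degree zero, and the other constituents $\F_{\lambda'}$ have $\lambda'>\lambda$. In particular $\F_\lambda\in\D_h$.

Choose a compact open subgroup $K$ with $\pi_{\psi,1}^K\neq0$. Choose a primitive idempotent $\epsilon$ of the completed Hecke algebra of level $K$ belonging to $\pi_{\psi,1}$. The functor $\omega(A)=\epsilon\,(i_1^*A)^K$ is $t$-exact on $\D_h$, and it counts the multiplicity of $\F_0$. For perverse $A\in\D_h$, define a representation $\Omega(A)$ of $H$ by
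\[
(\chi\otimes\Omega(A))^H=\omega(\chi\star A).
\]

Deform $R_\nu$ to a family $\widehat R_\nu$ over $k[t^{\pm1}]$ by twisting the $a$-th factor by the unramified character with value $t^{(m+1)^a}$. By (E1), the complex $(i_1^*\widehat R_\nu)^K$ is perfect over $k[t^{\pm1}]$. For $\nu=0$ it is a free module in degree zero. For $\nu\neq0$ it vanishes at a very general $t$, by Proposition \ref{prop:lines}, so its cohomology is torsion.

By Lemma \ref{lem:filt}, $\chi\star R_\lambda$ is filtered by the $R_{\lambda+\nu}$, where $\nu$ runs through the weights of $\chi$ with multiplicity. Hence the Euler characteristic of $\omega(\chi_\mu^\vee\star R_\lambda)$ is the multiplicity of the weight $\lambda$ in $\chi_\mu$. Only finitely many $\F_{\lambda'}$ contribute to it. Descending induction on $\lambda$ gives
\begin{equation}\label{eq:tri}
[\Omega(\F_\lambda):\chi_\lambda]=1,\qquad[\Omega(\F_\lambda):\chi_\mu]=0\quad\text{unless }\mu\geq\lambda .
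\end{equation}

\textbf{Step 3: a commutative algebra.} Define an $H$-algebra $\mathbf A$ by letting $(\chi\otimes\mathbf A)^H$ be the space of natural transformations $\omega\to\omega(\chi\star-)$ on the heart of $\D_h$. It acts on every $\Omega(A)$.

The equivariant $\mathbf A$-module $\Omega(\F_\lambda)$ is simple. Indeed, any two of the exact functors $\omega(\chi\star-)$ factor through a quotient category with objects of finite length, where they are pro-represented by projective objects. A non-zero element of $\omega(\chi\star\F_\lambda)$ is a surjection from such a projective to $\F_\lambda$, and any other map from a projective factors through it. Moreover, the ring $\mathbf A^H=\End(\omega)$ is local. So $\Omega(\F_0)$ is the only simple equivariant module with non-zero invariants.

Let $\widehat\Omega$ be the inverse limit of the modules $\Omega(\pH^0(\widehat R_0/(t-1)^i))$, taken in each isotypic component, modulo its torsion. Let $\mathbb T\subset H$ be the diagonal torus. By Step 2, $(\chi\otimes\widehat\Omega)^H$ is free of rank $\dim\chi^{\mathbb T}$ over $k[[t-1]]$.

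Take a power of Frobenius which acts trivially on $\rho$. It induces an endomorphism $u$ of $\mathcal C$, which makes $\widehat\Omega$ an equivariant $k[\mathfrak{gl}_m]$-module. This structure commutes with $\mathbf A$ by naturality. On the $a$-th graded piece of $\std\star\widehat R_0$, the operator $u$ acts by the scalar $u_a=\beta\,t^{f(m+1)^a}$, with constants $\beta\neq0$ and $f\neq0$. Hence $\prod_a(u-u_a)=0$ and $\det u=\prod_au_a$ on $\widehat\Omega$.

Over $k((t-1))$, these equations define the regular semisimple class $H/\mathbb T$, by the choice of the exponents. So $\widehat\Omega[1/(t-1)]$ is an equivariant sheaf on $H/\mathbb T$, and the ranks show that it is the structure sheaf. Its endomorphisms commute. Thus $\mathbf A$ acts on $\widehat\Omega$ through a commutative quotient.

The module $\widehat\Omega/(t-1)$ has non-zero invariants, so it has $\Omega(\F_0)$ as a subquotient. Therefore $\Omega(\F_0)$ is a commutative $H$-algebra with invariants $k$ and without proper non-zero invariant ideals. By \cite{Mag}, it equals $k[H/H']$ for a reductive subgroup $H'$. This subgroup contains the centre, and $\dim\chi^{H'}\leq\dim\chi^{\mathbb T}$ for all $\chi$.

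\textbf{Step 4: $H'=H$.} We argue as in Larsen's alternative, and may assume $m\geq2$. Equivariant $k[H/H']$-modules are representations of $H'$, and $\Omega(\chi_\mu\star\F_0)$ corresponds to $\chi_\mu|_{H'}$. So every constituent of $\chi_\mu|_{H'}$ corresponds to some $\Omega(\F_\lambda)$, and its multiplicity is $[\Omega(\F_\lambda):\chi_\mu]$.

By \eqref{eq:tri}, $\std|_{H'}$ is irreducible. So $\mathfrak{sl}_m$ has no $H'$-invariants, and \eqref{eq:tri} shows that it is irreducible too. Hence either $H'=H$, or $H'$ is finite modulo the centre. The second case contradicts $\dim\chi^{H'}\leq\dim\chi^{\mathbb T}$ for high tensor powers of $\End(\std)$.

Thus $\Omega(\chi_\lambda\star\F_0)=\chi_\lambda$. By \eqref{eq:tri}, this forces $\chi_\lambda\star\F_0\simeq\F_\lambda$.
\end{proof}

This proves the formula of Theorem \ref{thm:main}(2) for $\psi=\Delta^m$. Indeed, by Corollary \ref{cor:conc}(3), $\e$ identifies the non-zero functors $T^{(j)}[j]$ on $\D_h$. Hence
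\[
T\F_\lambda\simeq\bigoplus_j(\std\star\F_\lambda)\boxtimes\rho_{c+j}[-j],\qquad j=1-l,\,3-l,\,\dots,\,l-1 .
\]
The action of $W$ is the stated one because $\std\star\F_\lambda$ is semisimple and multiplicity free. We iterate, and use Schur--Weyl duality to obtain every $V$.

\subsection{Induction step I: identification of an Eisenstein series}\label{ss:ind}

We run the following argument twice.
\begin{itemize}
\item \textbf{Case 1.} The parameter $\psi$ is concentric of centre $c$, and the $\psi_a$ are its isotypic summands. Put $g(w)=3(w-c)^2$.
\item \textbf{Case 2.} The parameter $\psi$ is arbitrary, and the $\psi_a$ are its maximal concentric summands. Put $g(w)=w$.
\end{itemize}
In each case we already know that the $\F_{\psi_a,\chi_a}$ lie in $\D_{h_a}$ and satisfy the formula of Theorem \ref{thm:main}(2). For Case 1 this is \S\ref{ss:base}, and for Case 2 it is the result of Case 1.

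Let $\gamma_a$ be the average of $g$ over the weights of $\phi_{\psi_a}$. It equals $l_a^2-1$ in Case 1, where $l_a$ is the length, and $c_a$ in Case 2. Order the summands so that $\gamma_1>\dots>\gamma_r$. Put
\[
B_\chi=\boxtimes_a\F_{\psi_a,\chi_a},\qquad R_\chi=\Eis^-B_\chi .
\]

\begin{proposition}\label{prop:R}
The sheaf $\F_{\psi,\chi}$ lies in $\D_h$. It occurs once in $R_\chi$, in degree zero, and all other constituents of $R_\chi$ lie in $\Perv_{>\psi}$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:QR}(3), $R_\chi\in\D_h$. By Lemmas \ref{lem:serre} and \ref{lem:detect}, its constituents $\F_{\psi',\chi'}$ lie in $\D_h$ and satisfy $h_{\psi'}\geq h$. In Case 1 this forces $\psi'=\psi$. In Case 2 we use descending induction on $h$, so we know that $\K_h$ kills $\Perv_{>\psi}$.

Consider the shifted line bundle
\[
\Theta=\bigotimes_w\det(\V_w)^{g(w)}\,[\tr(g(s)h)].
\]
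The shift is the same for all compatible pairs with $x\in\Orb_h$. It is $0$ in Case 1, and $\tr(h^2)$ in Case 2 by \eqref{eq:trace}. By Proposition \ref{prop:exact}, $\Theta$ is $t$-exact on $\overline\D_h$. It commutes with $\Eis^-$ and $\CT_\psi$.

Each $\det(\bigoplus_{w'\geq w}\V_{w'})$ is the summand of top weight in an exterior power of $\V$. So the theorem for the $\psi_a$ computes the action of $\Theta$ on $\Bun_M$. We find $\Theta B_\chi\simeq\tau B_\chi$, where $\tau$ twists the $a$-th bundle by $\OO(\gamma_a)$.

\textbf{Step 1.} \emph{The functor $\CT_\psi$ is $t$-exact on $\D_h$.} Let $A\in\D_h$ be perverse. By Proposition \ref{prop:QR}(2), all constituents of $\CT_\psi A$ have the form $B_{\chi'}$. Suppose that one of them occurs in degree $j$. Then $\tau^NB_{\chi'}$ occurs in degree $j$ in
\[
\Theta^N\CT_\psi A\simeq\CT_\psi(\pH^0(\Theta^NA)),
\]
where we used Proposition \ref{prop:QR}(1). The stratum of $\tau^NB_{\chi'}$ lies in $\Bun_M^+$ for $N\gg0$ and in $\Bun_M^-$ for $N\ll0$. Lemma \ref{lem:cusp}(1) gives $j\geq0$ and $j\leq0$.

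\textbf{Step 2.} \emph{Let $\phi_{\psi'}=\phi$ and $h_{\psi'}=h$. Then $\CT_{\psi'}R_\chi$ is $B_\chi$ if $\psi'=\psi$, and is zero otherwise.} Let $M'$, $\gamma'$ and $\tau'$ be the data for $\psi'$; the functor $\Theta$ is the same. We view $\gamma$ and $\gamma'$ as vectors with $n$ entries.

Let $U\subset\Bun_{M'}$ be a quasi-compact open substack. The constituents of $\CT_{\psi'}R_\chi$ on $U$ correspond to those of $\CT_{\psi'}\Eis^-(\tau^NB_\chi)$ on $\tau'^NU$. For $N\ll0$, this constant term is a summand of the restriction to a set of bundles with slopes $N\gamma'+O(1)$. A bundle in the support of $\Eis^-(\tau^NB_\chi)$ has a flag with decreasing slopes $N\gamma+O(1)$. So there is no constituent unless $\gamma\leq\gamma'$ in the dominance order.

In Case 2, \eqref{eq:trace} shows that $\gamma$ and $\gamma'$ have the same Euclidean norm. Hence $\gamma\leq\gamma'$ forces $\gamma=\gamma'$ and $M=M'$. The claim now follows from Lemma \ref{lem:cusp}(2), because a concentric parameter $\psi_a$ is determined by $\phi_{\psi_a}$.

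\textbf{Step 3.} By Lemma \ref{lem:detect}, a constituent $\F_{\psi',\chi'}$ of $R_\chi$ with $h_{\psi'}=h$ is not killed by $\CT_{\psi'}$. The constituents in $\Perv_{>\psi}$ are killed by all these functors. Steps 1 and 2 show that there is exactly one constituent of the first kind. It lies in degree zero, it has $\psi'=\psi$, and its constant term is $B_\chi$. The map in Lemma \ref{lem:detect} then forces $\chi'=\chi$.
\end{proof}

In particular, $\D_h\cap\ker\K_h$ consists of the sheaves whose constituents lie in $\Perv_{>\psi}$, and $R_\chi\simeq\F_{\psi,\chi}$ in $\overline\D_h$.

\subsection{Induction step II: the Hecke operators}

We keep the two cases and work in $\overline\D_h$. By Lemma \ref{lem:filt} and the theorem for the $\psi_a$, the sheaf $T_V\F_{\psi,\chi}\simeq T_VR_\chi$ has a filtration whose associated graded is
\[
\bigoplus_{j,\chi'}\F_{\psi,\chi'}\boxtimes\Hom_{S_\psi}(\chi',V_j\otimes\chi)(-\tfrac j2)[-j].
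\]
The image of $-1\in\SL_2$ is central in $S_\psi$, so $\chi'$ determines the parity of $j$. All connecting maps between perverse cohomology sheaves therefore vanish. This gives Theorem \ref{thm:main}(1) up to semisimplification.

The map $\e^j:\pH^{-j}\to\pH^j(j)$ is an isomorphism on the graded pieces, by Corollary \ref{cor:conc}(3), and hence on $T_V\F_{\psi,\chi}$. By Deligne's criterion \cite{Del}, this complex is the direct sum of its shifted perverse cohomology sheaves. The decomposition can be chosen canonically, so it is $W$-equivariant.

It remains to prove semisimplicity. For $V=\std$, the graded pieces are indexed by $a$. In Case 1 they have different lengths, so the primitive decomposition for $\e$ separates them. In Case 2 they have different weights in each degree, so Frobenius separates them. In both cases the filtration splits. Each $\F_{\psi,\chi'}$ occurs in a given degree with an irreducible representation of $W$ as its multiplicity space.

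By iteration, $T^N\F_{\psi,\chi}$ is a sum of shifted irreducible sheaves, and each factor of $W^N$ acts semisimply on the multiplicity spaces. So does the diagonal, as $k$ has characteristic zero. Up to a twist by the determinant, every irreducible $V$ is a summand of some $\std^{\otimes N}$.

Thus the formula of Theorem \ref{thm:main}(2) holds in $\overline\D_h$. In Case 1 this category is $\D_h$, which is what Case 2 requires. Case 2 gives Theorem \ref{thm:main}(1).

If $\psi$ is generic, its nilpotent operator lies in the open orbit of $S_\phi$ on $\Hom_W(\phi,\phi(1))$. So $h_{\psi'}\leq h$ whenever $\phi_{\psi'}=\phi$. Then $\overline\D_h=\D_h$, and we obtain Theorem \ref{thm:main}(2).

\subsection{The non-generic case}

Suppose that the formula of Theorem \ref{thm:main}(2) holds for $V=\std$ and all $\chi$. We show that $\psi$ is generic. Put $\F=\F_{\psi,1}$. By assumption, for every $\K\in\Sph$, all constituents of $\K\star\F$ have the form $\F_{\psi,\chi}$.

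Let $\mathcal I$ be the cone of $\varepsilon:\K_h\to1$. For perverse $A$, we have $\mathcal I\star A\in\pD^{\leq0}$. The counit vanishes on $\pH^0(\mathcal I\star A)$, so this sheaf lies in $\ker\K_h$. Thus $\mathcal I[-1]$ is right $t$-exact on $\overline\D_h$, and its right adjoint $\mathcal I^\vee[1]$ is left $t$-exact there.

The sheaf $\mathcal I^\vee\star\mathcal I^\vee\star\F$ has no constituent in $\ker\K_h$, so it lies in $\pD^{\geq2}$. For $A\in\Perv_{>\psi}$ of parameter $\phi$ we have $\mathcal I\star A\simeq A$, and therefore
\[
\Ext^1(A,\F)=\Ext^1(A,\mathcal I^\vee\star\mathcal I^\vee\star\F)=0 .
\]

Let $\Pi=i_1^*R_1$, with $R_1$ as in Case 2. This is the Zelevinsky standard module of $\psi$, and $\pi_{\psi,1}$ is its unique irreducible subrepresentation \cite[Theorem 6.1]{Zel}. The image of $\pH^0R_1\to\pH^0(i_{1*}\Pi)$ contains $\F$, and by Proposition \ref{prop:R} the quotient lies in $\Perv_{>\psi}$. This extension splits, so $\pi_{\psi,1}$ is a direct summand of $\Pi$. Hence $\Pi$ is irreducible, and no two segments of $\psi$ are linked \cite[Theorem 4.2]{Zel}. This finishes the proof of Theorem \ref{thm:main}. \qed

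\section{Hecke eigensheaves for $\GL_n$}\label{s:eigen}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:ss}]
By Proposition \ref{prop:lines} we may assume (L). The maximal concentric summands of $\phi$ are its isotypic summands. By Lemma \ref{lem:filt} and Proposition \ref{prop:base},
\[
C_\chi\star R_1\simeq\Eis^-(C_\chi\star B_1)\simeq R_\chi .
\]
The first statement now follows from Proposition \ref{prop:R}. The parameter $\phi$ is generic if and only if $\Hom_W(\phi,\phi(1))=0$, and in that case there are no error terms. Conversely, if the isomorphism holds for all $\chi$, no $T\F_{\phi,\chi}$ has an error term. Then $\phi$ is generic by Theorem \ref{thm:main}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eigen}]
For each $\chi'$ we have
\[
\bigoplus_\chi\Hom_{S_\psi}(\chi',V_j\otimes\chi)\otimes\chi^\vee\simeq\chi'^\vee\otimes V_j .
\]
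With Theorem \ref{thm:main}(2), this gives the first formula. The second holds because $\F_{\psi,\chi'}$ vanishes on the open stratum of trivial bundles unless $\chi'=1$.
\end{proof}

\subsection{Scope of generalization}

For non-generic $\psi$ we do not compute the multiplicities of the error terms. Corollary \ref{cor:eigen} gives an isomorphism for each $V$, as in \cite{Ngu}, and we do not discuss higher coherences. The methods of Sections \ref{s:artin} and \ref{s:filt} should apply to other reductive groups, whereas Section \ref{s:proof} relies on the classification by segments. Characteristic zero coefficients are used in the derived Satake equivalence and in \S\ref{ss:base}.

\end{document}
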